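\documentclass{amsart}

\usepackage{amssymb}
\usepackage{mathtools}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fQ}{\mathfrak{Q}}
\newcommand{\fR}{\mathfrak{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dual}{\widehat{\phi}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\rank}{rank}

\numberwithin{equation}{section}

\begin{document}

\title[Average rank and points of order five]{On the average rank of elliptic curves with a point of order five}
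\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bhargava and Ho proved that elliptic curves over $\QQ$ with a rational point of order $2$ or $3$ have bounded average rank. For a point of order $5$, descent by isogeny only gives a bound growing like $\log\log$ of the height. We show unconditionally that the average rank is bounded in this family too, and that the $5$-Selmer rank has an exponentially decaying tail. As an application we obtain an Erd\H{o}s--Kac theorem for the $5$-rank of the Tate--Shafarevich group of the isogenous curve.
\end{abstract}
\maketitle

\section{Introduction and motivation}
Every elliptic curve over $\QQ$ with a rational point of order $5$ is isomorphic to
\begin{equation}\label{eq:curve}
E=E_{u,v}\colon\quad y^2+(v-u)xy-uv^2y=x^3-uvx^2
\end{equation}
for some coprime nonzero integers $u,v$. The point is $(0,0)$, and the discriminant is $u^5v^5Q$, where
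\[ Q=Q(u,v):=u^2-11uv-v^2.\]
Bhargava and Shankar \cite{BS} proved that the average rank of all elliptic curves over $\QQ$, ordered by height, is bounded. Curves with a nontrivial torsion point have density zero, so each torsion structure poses a separate problem. Boundedness was proved by Yu \cite{Yu} for full $2$-torsion, and by Bhargava and Ho \cite{BH} for a point of order $2$ or $3$. Cho and Jeong \cite{CJ} bounded the average analytic rank of curves with prescribed torsion, including a point of order $5$, assuming the Generalized Riemann Hypothesis. As far as we know, no unconditional bound independent of the height was available for order $5$. We give one here.

\begin{theorem}\label{thm:main}
Ordered by naive height, the elliptic curves over $\QQ$ with a rational point of order $5$ have bounded average rank. More precisely, there is an absolute constant $c>0$ such that, among these curves of height at most $H$, the proportion with $\dim\Sel_5(E)\ge n$ is $O(e^{-cn})$, uniformly in $H$ and $n$.
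\end{theorem}
All dimensions are over $\FF_5$, and $p,q$ denote primes. Let $\PP$ and $\EE$ refer to a pair $(u,v)$ chosen uniformly among the coprime pairs with $0<|u|,|v|\le X$. The invariants $c_4,c_6$ of \eqref{eq:curve} are binary forms of degrees $4$ and $6$ with nonzero resultant, so the height of $E_{u,v}$ is $\asymp\max(|u|,|v|)^{12}$. Each curve comes from at most $8$ pairs. Since $\rank E(\QQ)\le\dim\Sel_5(E)$, Theorem~\ref{thm:main} amounts to
\begin{equation}\label{eq:tail}
\PP\big(\dim\Sel_5(E)\ge n\big)\ll e^{-cn}.
\end{equation}

We recall what the first descent gives. Let $\phi\colon E\to E'$ be the isogeny with kernel generated by $(0,0)$, and $\dual$ its dual. Their Selmer groups $S^{\phi}\subseteq H^1(\QQ,\ZZ/5\ZZ)$ and $S^{\dual}\subseteq\QQ^*/\QQ^{*5}$ fit in an exact sequence
\begin{equation}\label{eq:exact}
0\longrightarrow S^{\phi}\longrightarrow\Sel_5(E)\longrightarrow S^{\dual}.
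\end{equation}
They were determined by Fisher \cite[Thm.~1]{Fisher}. Let $\mathcal{P}$ be the set of primes dividing $uv$. Let $\mathcal{Q}$ consist of the primes $q\equiv1\bmod5$ dividing $Q$, together with $5$ if $(u,v)$ satisfies a certain congruence that we shall not need. Then
\begin{equation}\label{eq:fisher}
\begin{split}
S^{\dual}&=\{d\in\QQ^*/\QQ^{*5}\text{ supported on }\mathcal{P}:\ d\in\QQ_q^{*5}\text{ for all }q\in\mathcal{Q}\},\\
S^{\phi}&=\{\chi\text{ of conductor supported on }\mathcal{Q}:\ \chi(p)=1\text{ for all }p\in\mathcal{P}\},
\end{split}
\end{equation}
where $\chi$ runs over primitive Dirichlet characters of order dividing $5$. These are the two kernels of one matrix, so
\begin{equation}\label{eq:ratio}
\dim S^{\dual}-\dim S^{\phi}=|\mathcal{P}|-|\mathcal{Q}|.
\end{equation}
The right-hand side has normal order $\frac32\log\log X$. To prove \eqref{eq:tail} we must therefore show that very few elements of $S^{\dual}$ survive the second descent. Write $W$ for the image of $\Sel_5(E)$ in $S^{\dual}$. Our main estimate is

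\begin{proposition}\label{prop:second}
For a sufficiently small absolute constant $\eta>0$ the following holds. Suppose $7\le z\le y^{\eta}$ and $y\le X$. Let $b$ be the product of the primes $5<p\le z$ dividing $uv$, and let $W_z$ be the group of $d\in W$ that are supported on the primes dividing $b$ and are fifth powers in $\QQ_5$. Let $\mathcal{G}$ be the event that $b\le y^{\eta}$ and that some prime $q>y$ with $q\equiv-1\bmod5$ divides $Q$ exactly once. Then
\[ \EE\big(\mathbf{1}_{\mathcal{G}}\,(|W_z|-1)\big)\ll\frac{\log X}{\log y}.\]
\end{proposition}
The group $S^\phi$ is easier to control.
\begin{proposition}\label{prop:first}
The probability that $S^{\phi}$ contains a nontrivial character of conductor at most $X^{1/10}$ and coprime to $5$ is $\ll(\log X)^{-1/200}$.
\end{proposition}

Klagsbrun and Lemke Oliver \cite{KLO} proved a central limit theorem for the analogue of \eqref{eq:ratio} for curves with a point of order $2$, and Chan and Verzobio \cite{CV} treated other families with an isogeny. Such results do not say whether a large Selmer group comes from rational points or from the Tate--Shafarevich group $\Sha$. Theorem~\ref{thm:main} decides this for our family.
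\begin{cor}\label{cor:EK}
As $X\to\infty$, the random variable
\[ \frac{\dim\Sha(E')[5]-\frac32\log\log X}{(\frac52\log\log X)^{1/2}}\]
converges in distribution to a standard Gaussian.
\end{cor}

The group $W$ is the kernel of the Cassels--Tate pairing on $S^{\dual}$, which Fisher \cite{FisherCT} showed how to compute for a given curve. Since $Q$ is a norm from $\QQ(\sqrt5)$, we can vary one large prime factor while keeping its cofactor and $b$ fixed. For each $d$, the condition $d\in W$ then prescribes the values at this prime of many ray class characters of $\QQ(\sqrt5,d^{1/5})$, and a large sieve bounds the number of such primes. The idea that a second descent is governed by the Frobenius of a varying prime goes back to R\'edei's work on class groups (see \cite{Stevenhagen}), and Smith \cite{Smith} developed it for $4$-Selmer groups of quadratic twists. Discarding large primes before estimating a Selmer group is a device used by Koymans, Pagano and Sofos \cite{KPS} in families of twists. Our method does not cover points of order $7$, for which $Q$ is replaced by a cubic form.

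We deduce Corollary~\ref{cor:EK} in \S\ref{sec:cor}, and derive Theorem~\ref{thm:main} from the two propositions in \S\ref{sec:reduc}. Proposition~\ref{prop:second} occupies \S\ref{sec:second}, and Proposition~\ref{prop:first} is proved in \S\ref{sec:first}.

\section{Proof of Corollary~\ref{cor:EK}}\label{sec:cor}
We begin with an estimate that is used throughout. Let $g$ be $uv$ or $Q$, and let $5\nmid m$. The coprime pairs with $m\mid g$ lie on at most $2^{\omega(m)}$ lattices of index $m$, where $\omega(m)$ counts the primes dividing $m$. Each lattice contains $O(X^2/m+1)$ primitive points of our box \cite[Lemma~2]{HB}. As $0<|g|\le13X^2$, this gives
\begin{equation}\label{eq:div}
\PP(m\mid g)\ll2^{\omega(m)}/m.
\end{equation}

There is an exact sequence $S^{\dual}\to\Sel_5(E')\to S^{\phi}$ in which the first map has kernel of order at most $5$. Both $\dim S^\phi$ and $\rank E'(\QQ)$ are at most $\dim\Sel_5(E)$. Hence \eqref{eq:ratio} gives
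\[ \dim\Sha(E')[5]=|\mathcal{P}|-|\mathcal{Q}|+O\big(1+\dim\Sel_5(E)\big),\]
and the error has bounded mean by \eqref{eq:tail}.

We treat $|\mathcal{P}|-|\mathcal{Q}|$ by the method of Billingsley \cite{Billingsley}. Put $z=X^{1/\log\log X}$. By \eqref{eq:div}, the expected number of primes $p>z$ dividing $uvQ$ is $O(\log\log\log X)$, which is negligible. The contribution of a prime $5<p\le z$ depends only on the point $(u:v)$ of the projective line modulo $p$. For a uniformly random point it is $1$ with probability $2/(p+1)$, it is $-1$ with probability $2\cdot\mathbf{1}_{p\equiv1\,(5)}/(p+1)$, and it is $0$ otherwise. By M\"obius inversion, $(u:v)$ is equidistributed modulo $m$ with error $O(m^{O(1)}X^{-1}\log X)$. Each fixed centred moment therefore agrees, up to $o(1)$, with that of the corresponding sum of independent variables. That sum has mean $\frac32\log\log z+O(1)$, variance $\frac52\log\log z+O(1)$ and bounded terms, so its normalized moments tend to the Gaussian ones. The corollary follows.

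\section{Reduction}\label{sec:reduc}
In this section we assume Propositions~\ref{prop:second} and~\ref{prop:first} and prove \eqref{eq:tail}. We may take $X$ large. For a set of primes $\mathcal{S}$, let $\omega_{\mathcal{S}}(g)$ count those dividing $g$. Expanding $\lambda^{\omega_{\mathcal{S}}(g)}$ as a divisor sum and using \eqref{eq:div}, we get
\begin{equation}\label{eq:moment}
\EE\,\lambda^{\omega_{\mathcal{S}}(g)}\ll\prod_{p\in\mathcal{S},\ p\le13X^2}\Big(1+\frac{2(\lambda-1)}{p}\Big)\qquad(1\le\lambda\le2,\ g\in\{uv,Q\}).
\end{equation}

Let $1\le w\le\frac13\log\log X$ and choose
\[ y=X^{e^{-w}},\qquad z=y^{\eta e^{-w}}.\]
We claim that each of the following statements fails with probability $O(e^{-w/2})$.
\begin{enumerate}
\item Some prime $q>y$ with $q\equiv-1\bmod5$ divides $Q$ exactly once.
\item We have $b\le y^\eta$, and the product of the primes $q\le z$ dividing $Q$ is at most $X^{1/10}$.
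\item Each of $uv$ and $Q$ has at most $8w$ prime factors exceeding $z$.
\item We have $\dim W_z\le2w$.
\end{enumerate}
For (1) we may suppose $y<X^{1/10}$. The form $Q$ splits into distinct linear factors modulo every prime $q\equiv-1\bmod5$. By an upper bound sieve, the probability that no such prime in $(y,X^{1/10}]$ divides $Q$ is $\ll(\log y/\log X)^{1/2}=e^{-w/2}$. The probability that $q^2\mid Q$ for some $q>y$ is $O(1/y)$ by \eqref{eq:div}. For (2), the logarithms of both products have mean $O(\log z)$ by \eqref{eq:div}, and we apply Markov's inequality. For (3), \eqref{eq:moment} with $\lambda=2$ bounds the probability of failure by $O(e^{4w}2^{-8w})$. Finally, (1) and (2) imply $\mathcal{G}$, and by Proposition~\ref{prop:second} the probability that $\mathcal{G}$ holds and (4) fails is $O(e^w25^{-w})$.

Suppose (1)--(4) hold and the event in Proposition~\ref{prop:first} does not occur. The subgroup $W_z$ is cut out of $W$ by one linear condition for each prime $p>z$ dividing $uv$, and at most four conditions at $2$, $3$ and $5$. Thus $\dim W\le10w+4$. The characters in $S^\phi$ that are unramified at $5$ and at all $q>z$ have conductor at most $X^{1/10}$, so they are trivial, and $\dim S^\phi\le8w+1$. From \eqref{eq:exact} we obtain
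\[ \PP\big(\dim\Sel_5(E)>23w\big)\ll e^{-w/2}+(\log X)^{-1/200}\ll e^{-w/100}.\]
Taking $w=n/30$ proves \eqref{eq:tail} for $30\le n\le10\log\log X$. Smaller $n$ are trivial. For larger $n$ we use $\dim\Sel_5(E)\le\omega(uv)+\omega(Q)+1$ and \eqref{eq:moment}, which bound the probability by $O(2^{-n/2}\log^2X)=O(e^{-n/10})$. This proves Theorem~\ref{thm:main}.

\section{Proof of Proposition~\ref{prop:second}}\label{sec:second}
Let $\zeta=e^{2\pi i/5}$, $K=\QQ(\zeta)$ and $k=\QQ(\sqrt5)$. We write $\alpha'$ for the conjugate of $\alpha\in k$. The ring $\OO_k$ has class number one and fundamental unit $\eps=(1+\sqrt5)/2$. Put
\[ \xi=u-\eps^5v,\qquad\text{so that}\qquad\xi\xi'=Q.\]
We represent a nontrivial class $d\in\QQ^*/\QQ^{*5}$ by a positive integer, let $\delta$ be its real fifth root, and set
\[ F=k(\delta),\qquad L=K(\delta),\qquad L_p=L\otimes\QQ_p.\]
The Galois group of $L/\QQ$ is generated by $\sigma\colon(\zeta,\delta)\mapsto(\zeta,\zeta\delta)$ and $\iota\colon(\zeta,\delta)\mapsto(\zeta^2,\delta)$, and $\iota\sigma=\sigma^2\iota$. Complex conjugation is $\tau=\iota^2$, and its fixed field is $F$. We let $\ZZ[\sigma]$ act exponentially and put
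\[ \Theta=\sigma+\sigma^{-1}-2=\sigma^{-1}(\sigma-1)^2.\]

For each pair $(u,v)$ satisfying $\mathcal{G}$, select a prime $q$ as in the definition of $\mathcal{G}$, and factor
\[ \xi=\xi_0\varpi,\qquad|\varpi\varpi'|=q,\qquad\varpi>0,\qquad1\le|\varpi/\varpi'|<\eps^2\]
in $\OO_k$. Then $q\nmid\xi_0\xi_0'$. Since $|\xi|,|\xi'|\le13X$,
\[ y<q\le Y,\qquad\text{where}\qquad Y=Y(\xi_0):=\frac{(35X)^2}{\max(|\xi_0|,|\xi_0'|)^2}.\]
Write $b=b_1b_2$ with $b_1\mid u$ and $b_2\mid v$, and note that $b$ is coprime to $5Q$. Define
\[ V=V(b,\xi_0):=\{e\in\QQ^*/\QQ^{*5}\text{ supported on the primes dividing }b:\ e\in\QQ_p^{*5}\text{ for all }p\mid5\xi_0\xi_0'\}.\]
Every unit of $\ZZ_p$ is a fifth power when $p\not\equiv0,1\bmod5$, so \eqref{eq:fisher} shows that $W_z\subseteq V$.

Now fix $\xi_0,b_1,b_2$ and a nontrivial $d\in V$. Let $\Omega$ be the set of $\varpi$ that come from a pair with these values of $\xi_0,b_1,b_2$ and with $d\in W_z$. As $q\equiv-1\bmod5$, the number $d$ has exactly one fifth root modulo $q$. Hence there is a unique prime $\fP_\varpi$ of $F$ of norm $q$ above $\varpi$.

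We need four lemmas, whose proofs are postponed to the subsections below. The first two are algebraic.

\begin{lem}\label{lem:norm}
If $d\in W$ is nontrivial, then there is $\beta\in F^*$ with $N_{L/K}\beta=\eps^5\xi'/\xi$ and the following properties.
\begin{enumerate}
\item For $p\nmid5Q$, the part of $\beta\OO_L$ above $p$ equals $\fd^{\Theta}$ for a fractional ideal $\fd$ supported above $p$.
\item For $p\mid uv$ with $p\ne5$, we have $\beta\in\kappa_p(L_p^*)^{\Theta}$ for some $\kappa_p\in\OO_K\otimes\ZZ_p$, where $\kappa_p\equiv\eps'\bmod p$ if $p\mid u$ and $\kappa_p\equiv\eps\bmod p$ if $p\mid v$.
\end{enumerate}
\end{lem}

\begin{lem}\label{lem:chars}
There are $J\ge|V|/25$ ray class characters $\Psi_1,\ldots,\Psi_J$ of $F$ modulo $b$ such that each $\Psi_j(\fP_\varpi)$ is constant for $\varpi\in\Omega$. For $i\ne j$, the character $\Psi_i\overline{\Psi_j}$ does not agree with any function of $N_{F/k}\fP$ at all but finitely many primes $\fP$.
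\end{lem}

The third is a large sieve inequality over primes, of the kind found in \cite{Weiss}. We include a proof because our characters may have infinite order.
\begin{lem}\label{lem:ls}
There is an absolute constant $\eta_0>0$ such that the following holds for $Y\ge y\ge2$. Let $F$ be a field of degree $10$, and $\Lambda$ a family of unitary Hecke characters of $F$ whose archimedean parameters are $O(1)$. Suppose that $|\Lambda|$, the absolute discriminant of $F$ and the norms of the moduli are at most $y^{\eta_0}$. Suppose also that no quotient of two distinct members of $\Lambda$ is induced by a character $N(\cdot)^{it}$ with $t$ real. Then, for complex numbers $a_\fP$ supported on primes with $y<N\fP\le Y$,
\[ \sum_{\lambda\in\Lambda}\Big|\sum_{\fP}a_\fP\lambda(\fP)\Big|^2\ll\frac{Y}{\log y}\sum_\fP|a_\fP|^2.\]
\end{lem}

For $p>5$ let $T_p=(\OO_k/p)^*/\FF_p^*$, a group of order $n_p=p-(\frac5p)$. Let $\mathcal{S}$ be the set of primes $5<p\le z$ not dividing $\xi_0\xi_0'$. It contains every prime factor of $b$.
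\begin{lem}\label{lem:count}
We have
\[ |\Omega|\ll\frac{Y}{|V|\log y}\,P(b_1,b_2),\qquad\text{where}\qquad P(b_1,b_2):=\prod_{p\mid b}\frac1{n_p}\prod_{p\in\mathcal{S},\ p\nmid b}\Big(1-\frac2{n_p}\Big).\]
\end{lem}

Summing Lemma~\ref{lem:count} over $d$ cancels the factor $|V|$. For fixed $\xi_0$ we have $\sum_{b_1,b_2}P(b_1,b_2)\le1$, since each $p\in\mathcal{S}$ divides $b_1$, divides $b_2$, or divides neither. The pair $(u,v)$ is determined by $\xi_0$ and $\varpi$, so
\[ \sum_{(u,v)\in\mathcal{G}}(|W_z|-1)\ll\frac1{\log y}\sum_{\xi_0\ne0,\ Y(\xi_0)\ge1}Y(\xi_0)\ll\frac{X^2\log X}{\log y}.\]
This is Proposition~\ref{prop:second}.

\subsection{Proof of Lemma~\ref{lem:norm}}
The kernel of $\dual$ is isomorphic to $\mu_5$, so it has a generator $T\in E'(K)$. The ratio $t=u/v$ is a coordinate on $X_1(5)$. Passing from $(E,(0,0))$ to $(E',T)$ is an Atkin--Lehner automorphism, which exchanges the cusps $\{0,\infty\}$ and $\{\eps^5,\eps'^5\}$. After replacing $T$ by $2T$ if necessary, this determines it: over $K$,
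\[ (E',T)\cong(E_{t^*,1},(0,0)),\qquad t^*=\eps'^5\xi/\xi'\]
(see also \cite{Fisher}). Consider the function on $E'$ given by
\[ G(R)=\frac{x(R)-x(T)}{x(2T)-x(T)}.\]
It is defined over $k$, does not depend on the Weierstrass model, and has divisor $(T)+(-T)-2(O)$. The product of its translates by the multiples of $T$ is therefore constant. On $E_{t^*,1}$ we have $x(T)=0$ and $x(2T)=t^*$, and the derivative of $x$ with respect to the invariant differential is $\mp t^*$ at $\pm T$. Letting $R\to O$ we find
\begin{equation}\label{eq:product}
\prod_{i=0}^4G(R+iT)=-\frac1{t^*}=\frac{\eps^5\xi'}{\xi}.
\end{equation}

Identify $\ker\dual$ with $\mu_5$ by $T\mapsto\zeta$. Since $d\in W$, some class in $\Sel_5(E)$ is represented by a cocycle $(s_g)$ with $\phi(s_g)=g(\delta)/\delta$. Let $C$ be the associated genus one curve. It has points everywhere locally, and there is an isomorphism $j\colon C\to E$ over $\overline{\QQ}$ with $j^g=j+s_g$. The map $\rho=\phi\circ j\colon C\to E'$ is then defined over $\QQ(\delta)$ and satisfies $\rho^\sigma=\rho+T$.

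Let $D=\rho^*(O)$. The divisor $D^{\sigma}-D=\rho^*((-T)-(O))$ is principal because $\dual(T)=O$. So the class of $D$ is Galois invariant. As $C$ has points everywhere locally, the obstruction in the Brauer group of $\QQ$ vanishes, and this class contains a divisor $D_0$ defined over $\QQ$ (see \cite{Cassels}). Choose a function $f$ on $C$, defined over $\QQ(\delta)$, with divisor $D-D_0$. The functions $G\circ\rho$ and $f^\Theta$ have the same divisor, and so
\[ G\circ\rho=\beta f^{\Theta}\]
for a constant $\beta\in L^*$. Both functions are fixed by $\tau$, hence $\beta\in F^*$. Taking norms and using \eqref{eq:product} gives $N_{L/K}\beta=\eps^5\xi'/\xi$.

For a prime $p$, evaluate this identity at a point of $C(\QQ_p)$ outside the supports of $D_0$ and the conjugates of $D$. We obtain $R\in E'(L_p)$ with
\[ R^\sigma=R+T,\qquad\beta\in G(R)(L_p^*)^{\Theta}.\]
It is enough to prove (1) and (2) with $G(R)$ in place of $\beta$.

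Suppose first that $p\nmid5uvQ$. Then $E'$ has good reduction and the multiples of $T$ stay distinct modulo the primes above $p$. On the smooth model the divisor of $G$ is still $(T)+(-T)-2(O)$, with no vertical component. Let $\fd$ be the ideal whose exponent at each prime above $p$ is the intersection number of the sections $R$ and $O$. The ideals attached in this way to $R\pm T$ are $\fd^{\sigma^{\pm1}}$. Thus $G(R)$ generates $\fd^\Theta$, which proves (1) for these $p$.

Suppose next that $p\mid uv$ and $p\ne5$. Modulo $p$, equation \eqref{eq:curve} becomes $y(y+(v-u)x)=x^3$. So $E$ has split multiplicative reduction and $(0,0)$ reduces to the node. It follows that $E'$ is a Tate curve over $\QQ_p$, with parameter $q_0$ say, and that $\ker\dual$ is the image of $\mu_5$ under the uniformization. Let $\zeta_0\in K\otimes\QQ_p$ be the fifth root of unity corresponding to $T$. Represent $R$ by $a\in L_p^*$ with $|q_0|<|a|\le1$ in every factor of $L_p$. This normalization forces $a^\sigma=\zeta_0a$. On the Tate model we have \cite[Prop.~V.3.2]{Silverman}
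\[ x(a_1)-x(a_2)=-\frac{a_2\,\vartheta(a_1a_2)\vartheta(a_1/a_2)}{\vartheta(a_1)^2\vartheta(a_2)^2},\qquad\vartheta(a):=(1-a)\prod_{n\ge1}\frac{(1-q_0^na)(1-q_0^n/a)}{(1-q_0^n)^2}.\]
Consequently $G(R)=\kappa_p\vartheta(a)^{\Theta}$, where
\[ \kappa_p=\frac{\vartheta(\zeta_0^2)^2}{\vartheta(\zeta_0)\vartheta(\zeta_0^3)}\equiv-\zeta_0^2-\zeta_0^3\bmod p.\]
This shows that $\kappa_p^2\equiv\kappa_p+1$, and hence $\kappa_p^5\equiv5\kappa_p+3\bmod p$. On the other hand \eqref{eq:product} gives $\kappa_p^5=\eps^5\xi'/\xi$, which is congruent to $\eps'^5=5\eps'+3$ if $p\mid u$ and to $\eps^5=5\eps+3$ if $p\mid v$. This proves (2). Since $\kappa_p$ is a unit, it also proves (1) for the remaining primes.

\subsection{Proof of Lemma~\ref{lem:chars}}
Let $\ff$ be the product of the primes of $L$ dividing $b$, and let $A$ be the ray class group of $L$ modulo $\ff$. For $e\in V$ the extension $L(e^{1/5})/L$ is unramified outside $b$ and at most tamely ramified at $b$. So the quintic residue symbol $\chi_e(\fa)=(e/\fa)$ defines a character of $A$. It is trivial on the primes above $5\xi_0\xi_0'$, by the definition of $V$. It is also trivial on ideals extended from $K$, since their norms to $K$ are fifth powers. As $e$ is rational,
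\begin{equation}\label{eq:equiv}
\chi_e(\sigma\fa)=\chi_e(\fa),\qquad\chi_e(\iota\fa)=\chi_e(\fa)^2.
\end{equation}

Let $V_1$ be the group of $e\in V$ for which $\chi_e$ is trivial on the $\sigma$-invariant classes in $A$. We show that $[V:V_1]\le5$, by the argument behind Chevalley's ambiguous class number formula. Let $\Gamma$ be the group of pairs $(\fa,\alpha)$, where $\fa$ is a fractional ideal coprime to $b$, $\fa^{\sigma-1}=\alpha\OO_L$ and $\alpha\equiv1\bmod\ff$. It maps onto the invariant classes. The norm $N_{L/K}\alpha$ lies in the group $U$ of units of $K$ congruent to $1$ modulo $b$. This group is infinite cyclic, because $b$ has a prime factor exceeding $5$. Thus the pairs with $N_{L/K}\alpha\in U^5$ form a subgroup of $\Gamma$ of index at most $5$, and it suffices to show that $\chi_e(\fa)=1$ for these pairs and all $e\in V$. Dividing $\alpha$ by an element of $U$, we may assume $N_{L/K}\alpha=1$. Then
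\[ \gamma=\tfrac15\big(1+\alpha+\alpha^{1+\sigma}+\alpha^{1+\sigma+\sigma^2}+\alpha^{1+\sigma+\sigma^2+\sigma^3}\big)\]
satisfies $\gamma\equiv1\bmod\ff$ and $\alpha=\gamma^{1-\sigma}$. The ideal $\gamma\fa$ is $\sigma$-invariant and coprime to $b$. Since $d\in V$, the extension $L/K$ is unramified outside $b$, so $\gamma\fa$ is extended from $K$. Hence $\chi_e(\fa)=\chi_e(\gamma\fa)=1$.

For $e\in V_1$ the formula
\begin{equation}\label{eq:psi}
\psi_e(\fa^{\sigma-1})=\chi_e(\fa)
\end{equation}
defines a character of $A^{\sigma-1}$, which we extend to $A$ in any way. By \eqref{eq:equiv}, $\psi_e$ is trivial on $A^{(\sigma-1)^2}=A^\Theta$. Define a ray class character of $F$ modulo $b$ by
\[ \Psi_e(\fa)=\psi_e(\iota\fa\,\OO_L)/\psi_e(\fa\,\OO_L).\]
We take for $\Psi_1,\ldots,\Psi_J$ the characters $\Psi_e$, with $e$ running over representatives of $V_1/(V_1\cap\langle d\rangle)$. Then $J\ge|V|/25$, and the construction does not involve $\varpi$.

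Let $\varpi\in\Omega$, and let $\beta$ be supplied by Lemma~\ref{lem:norm} for the corresponding curve. View $\psi_e$ as an id\`ele class character. The product of its local components at $\beta$ is $1$, and we sort them according to the rational prime $p$ below.

If $p\mid b$, then Lemma~\ref{lem:norm}(2) allows us to replace $\beta$ by $\eps'$ or $\eps$, according as $p\mid b_1$ or $p\mid b_2$. These factors do not depend on $\varpi$. If $p\nmid5bQ$, the factor is $1$ by Lemma~\ref{lem:norm}(1).

The part of $\beta\OO_L$ above $5\xi_0\xi_0'$ has norm $(\xi_0'/\xi_0)\OO_K$. Two ideals supported on these primes and having the same norm differ by $\fa^{\sigma-1}$, with $\fa$ supported on the same primes. For such $\fa$ we have $\psi_e(\fa^{\sigma-1})=\chi_e(\fa)=1$. So this contribution does not depend on $\varpi$ either.

Only $p=q$ is left. The prime $\varpi$ is inert in $K$ and then splits completely in $L$. The primes above it are $\sigma^i\fQ$, where $\fQ=\fP_\varpi\OO_L$, and $\tau$ sends $\sigma^i\fQ$ to $\sigma^{-i}\fQ$. The part of $\beta\OO_L$ above $\varpi$ is $\tau$-invariant and has norm $\varpi^{-1}\OO_K$. Hence it equals
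\[ \fQ^{-1+m_1(\sigma+\sigma^{-1}-2)+m_2(\sigma^2+\sigma^{-2}-2)}\]
for some integers $m_1,m_2$. Both expressions in parentheses are divisible by $(\sigma-1)^2$, so this part contributes $\psi_e(\fQ)^{-1}$. In the same way the part above $\varpi'$ contributes $\psi_e(\iota\fQ)$. Together they give $\Psi_e(\fP_\varpi)$, which is therefore constant on $\Omega$.

For the last assertion, take distinct representatives $e_1,e_2$, and put $e=e_1/e_2$, $\psi=\psi_{e_1}/\psi_{e_2}$ and $\Psi=\Psi_{e_1}/\Psi_{e_2}$. Since $e\notin\langle d\rangle$, Kummer theory shows that $e$ is not a fifth power in $L$. By the Chebotarev density theorem there are infinitely many primes $\fR$ of $L$, completely split over $\QQ$, with $\chi_e(\fR)\ne1$. The primes $\fP_0,\fP_1$ of $F$ below $\fR,\sigma\fR$ have the same norm to $k$, and
\[ \Psi(\fP_i)=\prod_{j=0}^3\psi(\iota^j\sigma^i\fR)^{(-1)^{j+1}}\qquad(i=0,1).\]
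Now $\iota^j\sigma=\sigma^{2^j}\iota^j$, so \eqref{eq:equiv} and \eqref{eq:psi} give $\psi(\iota^j\sigma\fR)=\psi(\iota^j\fR)\chi_e(\fR)^{4^j}$. Therefore
\[ \Psi(\fP_1)/\Psi(\fP_0)=\chi_e(\fR)^{-1+4-16+64}=\chi_e(\fR)\ne1,\]
as required.

\subsection{Proof of Lemma~\ref{lem:ls}}
Let $r_F$ be the residue of the Dedekind zeta function of $F$ at $1$. We use Mellin inversion, move the contour to $\Re s=1/2$ and apply the convexity bound. For $x>0$ and distinct $\lambda_1,\lambda_2\in\Lambda$ this gives
\begin{equation}\label{eq:smooth}
\sum_\fn e^{-N\fn/x}=r_Fx+O(y^{C\eta_0}x^{1/2}),\qquad\sum_\fn\lambda_1\overline{\lambda_2}(\fn)e^{-N\fn/x}\ll y^{C\eta_0}x^{1/2},
\end{equation}
with $C$ absolute. Put $R=y^{1/100}$ and $Z=\sum_{N\fn\le R}1/N\fn\ge1$. Integrate the first formula against $x^{-2}dx$ over $[R^{1/4},R^{1/2}]$. If $\eta_0$ is small enough, we obtain
\[ r_F\log R\ll1+\sum_\fn\frac{e^{-N\fn/R^{1/2}}}{N\fn}\ll Z.\]

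Let $\varrho_\fd$ be Selberg's weights for sifting the ideals of $F$. They are supported on $N\fd\le R$ and satisfy
\[ \varrho_{(1)}=1,\qquad|\varrho_\fd|\le1,\qquad\sum_{\fd_1,\fd_2}\frac{\varrho_{\fd_1}\varrho_{\fd_2}}{N[\fd_1,\fd_2]}\le\frac1Z.\]
The nonnegative function $\nu(\fn)=e^{-N\fn/Y}(\sum_{\fd\mid\fn}\varrho_\fd)^2$ is at least $1/e$ on primes with $y<N\fP\le Y$. There are $O(R^2)$ ideals of norm at most $R$. Expanding the square and using \eqref{eq:smooth}, we get
\[ \sum_\fn\nu(\fn)\le\frac{r_FY}{Z}+O(R^4y^{C\eta_0}Y^{1/2})\ll\frac{Y}{\log y},\qquad\sum_\fn\nu(\fn)\lambda_1\overline{\lambda_2}(\fn)\ll Y^{2/3}\quad(\lambda_1\ne\lambda_2).\]
Hence, for all complex numbers $c_\lambda$,
\[ \sum_{y<N\fP\le Y}\Big|\sum_{\lambda}c_\lambda\lambda(\fP)\Big|^2\ll\Big(\frac Y{\log y}+|\Lambda|Y^{2/3}\Big)\sum_\lambda|c_\lambda|^2\ll\frac Y{\log y}\sum_\lambda|c_\lambda|^2.\]
The lemma follows by duality.

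\subsection{Proof of Lemma~\ref{lem:count}}
We may assume $\Omega$ is nonempty. Let $\mathcal{M}$ be the set of products $m=m_1m_2$, where $m_1\mid b$ and $m_2\le z$ is a product of distinct primes of $\mathcal{S}$ not dividing $b$. Let $\mathcal{X}_m$ be the set of characters of $\prod_{p\mid m}T_p$ that are nontrivial on every factor. Put
\[ \Sigma=\sum_{m\in\mathcal{M}}\sum_{\chi\in\mathcal{X}_m}\Big|\sum_{\varpi\in\Omega}\chi(\varpi)\Big|^2.\]
We compare a lower and an upper bound for $\Sigma$.

The lower bound is Montgomery's argument \cite{MontgomeryNote}. For $p\in\mathcal{S}$, the image of $\xi=\xi_0\varpi$ in $T_p$ is $1$ exactly when $p\mid v$, and it is $\eps^5$ exactly when $p\mid u$. These two classes are distinct. Thus $\Omega$ avoids a set of $\nu_p$ classes of $T_p$, where $\nu_p=n_p-1$ if $p\mid b$ and $\nu_p=2$ otherwise. Put $h(p)=\nu_p/(n_p-\nu_p)$ and extend $h$ multiplicatively. Let $g_p$ equal $-1/h(p)$ on the avoided classes and $1$ on the others. It has mean $0$ and mean square $1/h(p)$. The product $\prod_{p\mid m}g_p$ is a linear combination of the characters in $\mathcal{X}_m$, and it equals $1$ on $\Omega$. By Parseval and Cauchy--Schwarz,
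\[ \sum_{\chi\in\mathcal{X}_m}\Big|\sum_{\varpi\in\Omega}\chi(\varpi)\Big|^2\ge h(m)|\Omega|^2.\]
We have $\sum_{m_1\mid b}h(m_1)=\prod_{p\mid b}n_p$, and
\[ \sum_{m_2}h(m_2)\gg\prod_{p\in\mathcal{S},\ p\nmid b}(1+h(p))=\prod_{p\in\mathcal{S},\ p\nmid b}\Big(1-\frac2{n_p}\Big)^{-1}.\]
To see the last bound, keep only the primes below a small fixed power of $z$, which changes the product by a bounded factor. Among all squarefree products $m_2$ of these primes, weighted by $h(m_2)$, the mean of $\log m_2$ is at most $\frac12\log z$. So at least half of the weight lies on $m_2\le z$. We conclude that
\begin{equation}\label{eq:lower}
\Sigma\gg|\Omega|^2/P(b_1,b_2).
\end{equation}

For the upper bound we turn each $\chi$ into a Hecke character. Choose $0\le t_\chi<\pi/\log\eps$ with $\chi(\eps)\eps^{2it_\chi}=1$. Then
\[ \lambda_\chi(\alpha\OO_k)=\chi(\alpha)|\alpha/\alpha'|^{it_\chi}\]
is a Hecke character of $k$, and distinct $\chi$ give distinct characters. Let $\Lambda$ be the family of products $\Psi_j\cdot(\lambda_\chi\circ N_{F/k})$, with $\Psi_j$ from Lemma~\ref{lem:chars}.

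We check the hypotheses of Lemma~\ref{lem:ls}. Suppose that the quotient of the members indexed by $(i,\chi_1)$ and $(j,\chi_2)$ is induced by $N(\cdot)^{it}$. Evaluating it at rational integers congruent to $1$ modulo the moduli shows that $t=0$. Lemma~\ref{lem:chars} then gives $i=j$. Since $F/k$ has no nontrivial abelian subextension, the norm map on id\`ele class groups is onto, by the norm limitation theorem. Hence $\chi_1=\chi_2$. Next, $F$ is unramified outside $5b$, and $J\le5^{\omega(b)}\le b$. So $|\Lambda|$, the discriminant and the norms of the moduli are at most $(bz)^{O(1)}$, which is at most $y^{\eta_0}$ if $\eta$ is small enough.

Put $s_\varpi=\log|\varpi/\varpi'|\in[0,2\log\eps)$. Then
\[ \chi(\varpi)=\lambda_\chi(N_{F/k}\fP_\varpi)\sum_{l\ge0}\frac{(-it_\chi s_\varpi)^l}{l!}.\]
Apply Lemma~\ref{lem:ls} with coefficients $s_\varpi^l$ for each $l$, and sum over $l$ by Minkowski's inequality. As each $\Psi_j(\fP_\varpi)$ is constant on $\Omega$, this gives
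\[ J\,\Sigma=\sum_{j\le J}\sum_{m\in\mathcal{M}}\sum_{\chi\in\mathcal{X}_m}\Big|\sum_{\varpi\in\Omega}\Psi_j(\fP_\varpi)\chi(\varpi)\Big|^2\ll\frac{Y}{\log y}|\Omega|.\]
Combining this with \eqref{eq:lower} and $J\ge|V|/25$ proves the lemma.

\section{Proof of Proposition~\ref{prop:first}}\label{sec:first}
Apply \eqref{eq:moment} with $\lambda=6/5$ to the primes $q\equiv1\bmod5$. The probability that more than $\frac35\log\log X$ of them divide $Q$ is
\[ \ll(\log X)^{\frac1{10}-\frac35\log\frac65}\ll(\log X)^{-1/200}.\]
So it suffices to sum $\PP(\chi\in S^\phi)$ over characters $\chi$ of order $5$ whose conductor $f\le X^{1/10}$ is a product of at most $\frac35\log\log X$ distinct primes $q\equiv1\bmod5$. There are $4^{\omega(f)}$ characters for each $f$.

If $\chi\in S^\phi$ then $f\mid Q$, which confines $(u,v)$ to at most $2^{\omega(f)}f$ classes modulo $f$. Also $uv$ has no prime factor $p$ with $\chi(p)\ne1$. In each class we apply an upper bound sieve to $u$ and to $v$, and we detect the condition $\chi(p)=1$ by the powers of $\chi$. We obtain
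\begin{equation}\label{eq:chi}
\begin{split}
\PP(\chi\in S^\phi)&\ll\frac{2^{\omega(f)}}f\prod_{p\le X,\ \chi(p)\ne0,1}\Big(1-\frac1p\Big)^2\\
&\ll\frac{2^{\omega(f)}}f\,\frac{(\log\log X)^2}{(\log X)^{8/5}}\prod_{j=1}^4\Big|L\Big(1+\frac1{\log X},\chi^j\Big)\Big|^{2/5}.
\end{split}
\end{equation}

Call $\chi$ exceptional if one of these four $L$-functions vanishes in the disc $|s-2|\le11/10$. By Montgomery's zero-density estimate \cite[Thm.~12.2]{Montgomery}, only $O(M^{1/2})$ primitive characters of conductor at most $M$ have a zero with $\Re s\ge9/10$ and $|\Im s|\le2$. We always have $L(s,\chi^j)\ll\log f$ for real $s\ge1$. Summing \eqref{eq:chi} over dyadic ranges of $f$, we see that the exceptional characters contribute $O((\log X)^{-3/2})$.

Suppose $\chi$ is not exceptional. The Borel--Carath\'eodory theorem gives $\log L(s,\chi^j)\ll\log X$ for $|s-2|\le21/20$. The Euler product gives $\log L(s,\chi^j)\ll\log\log\log X$ for $|s-2|\le1-1/\log\log X$. By the three circles theorem the second bound persists for $|s-2|\le1$, so the last product in \eqref{eq:chi} is at most $(\log\log X)^{O(1)}$. Finally, the restriction on $\omega(f)$ gives
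\[ \sum_f\frac{8^{\omega(f)}}f\le\Big(\frac{10}3\Big)^{\frac35\log\log X}\prod_{q\le X,\ q\equiv1\,(5)}\Big(1+\frac{12}{5q}\Big)\ll(\log X)^{\frac35\log\frac{10}3+\frac35}\ll(\log X)^{4/3}.\]
The characters that are not exceptional therefore contribute $O((\log X)^{-1/4})$, and the proposition is proved.

\begin{thebibliography}{99}

\bibitem{BH} M.~Bhargava and W.~Ho. On average sizes of Selmer groups and ranks in families of elliptic curves having marked points. arXiv:2207.03309, 2022.

\bibitem{BS} M.~Bhargava and A.~Shankar. Binary quartic forms having bounded invariants, and the boundedness of the average rank of elliptic curves. \emph{Ann. of Math. (2)}, 181:191--242, 2015.

\bibitem{Billingsley} P.~Billingsley. On the central limit theorem for the prime divisor function. \emph{Amer. Math. Monthly}, 76:132--139, 1969.

\bibitem{Cassels} J.~W.~S. Cassels. Arithmetic on curves of genus 1. IV. Proof of the Hauptvermutung. \emph{J. Reine Angew. Math.}, 211:95--112, 1962.

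\bibitem{CV} S.~Chan and M.~Verzobio. Selmer groups of families of elliptic curves with an $\ell$-isogeny. Preprint, 2025.

\bibitem{CJ} P.~J. Cho and K.~Jeong. The average analytic rank of elliptic curves with prescribed torsion. \emph{J. Lond. Math. Soc. (2)}, 107:616--657, 2023.

\bibitem{Fisher} T.~Fisher. Some examples of 5 and 7 descent for elliptic curves over $\QQ$. \emph{J. Eur. Math. Soc.}, 3:169--201, 2001.

\bibitem{FisherCT} T.~Fisher. The Cassels--Tate pairing and the Platonic solids. \emph{J. Number Theory}, 98:105--155, 2003.

\bibitem{HB} D.~R. Heath-Brown. Diophantine approximation with square-free numbers. \emph{Math. Z.}, 187:335--344, 1984.

\bibitem{KLO} Z.~Klagsbrun and R.~J. Lemke Oliver. The distribution of the Tamagawa ratio in the family of elliptic curves with a two-torsion point. \emph{Res. Math. Sci.}, 1:Art.~15, 2014.

\bibitem{KPS} P.~Koymans, C.~Pagano, and E.~Sofos. Elliptic fibrations and $3\cdot2^k$. Preprint, 2024.

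\bibitem{MontgomeryNote} H.~L. Montgomery. A note on the large sieve. \emph{J. London Math. Soc.}, 43:93--98, 1968.

\bibitem{Montgomery} H.~L. Montgomery. \emph{Topics in multiplicative number theory}. Lecture Notes in Mathematics 227. Springer, 1971.

\bibitem{Silverman} J.~H. Silverman. \emph{Advanced topics in the arithmetic of elliptic curves}. Graduate Texts in Mathematics 151. Springer, 1994.

\bibitem{Smith} A.~Smith. Governing fields and statistics for 4-Selmer groups and 8-class groups. arXiv:1607.07860, 2016.

\bibitem{Stevenhagen} P.~Stevenhagen. R\'edei reciprocity, governing fields and negative Pell. \emph{Math. Proc. Cambridge Philos. Soc.}, 172:627--654, 2022.

\bibitem{Weiss} A.~Weiss. The least prime ideal. \emph{J. Reine Angew. Math.}, 338:56--94, 1983.

\bibitem{Yu} G.~Yu. Average size of 2-Selmer groups of elliptic curves, I. \emph{Trans. Amer. Math. Soc.}, 358:1563--1584, 2006.

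\end{thebibliography}

\end{document}
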